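\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\BM}{\mathfrak B_M}
\newcommand{\sd}{\mathsf d}
\newcommand{\sdb}{\bar{\mathsf d}}
\newcommand{\pr}{\mathsf p}
\newcommand{\hf}{\tfrac12}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
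\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Optimal enhanced dissipation for the 2D Navier--Stokes equations driven by arbitrarily weak transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes and Euler equations driven by a fixed transport noise with finitely many Fourier modes and isotropic strain. We prove that, however weak the noise is compared with the vorticity, every bounded solution relaxes to the uniform state at an exponential rate independent of the viscosity $\nu\in[0,1]$. Enstrophy is therefore dissipated on the time scale $\log(1/\nu)$ instead of $1/\nu$, and this scale is optimal. The main ingredient is an identity that controls the pressure gradient by iterated Lie brackets of the Euler vector field with the noise.
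\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the relaxation of solutions to the SPDE
\begin{equation}\label{eq:intro}
\partial_t\om+u\cdot\nabla\om+\sqrt2K\,\xi\circ\nabla\om=\nu\Delta\om,\qquad u=\nabla^\perp\Delta^{-1}\om,
\end{equation}
on the two-dimensional torus. Here $\om$ is the mean-free \emph{vorticity}, $\nu\ge0$ is the \emph{viscosity} and $K>0$ is the \emph{noise intensity}. The Gaussian vector field $\xi$ is divergence-free, smooth in space and white in time, and $\circ$ denotes the Stratonovich product.

Gess, Gvalani and Martini \cite{GGM} showed that such a noise, if it is strong enough, leaves the uniform state as the only stationary state of a McKean--Vlasov equation with smooth interaction and positive diffusivity. After a constant is added to $\om$, equation \eqref{eq:intro} is a McKean--Vlasov equation of the same type, namely that of point vortices with common noise. Its interaction is singular, and we are interested in weak noise and vanishing diffusivity.

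\paragraph{Steady states and slow relaxation.}
For $K=\nu=0$, equation \eqref{eq:intro} conserves the kinetic energy $\norm u_2^2$. It has infinite-dimensional families of steady states, many of which are nonlinearly stable. For $K=0$ and $\nu>0$, an eigenfunction of the Laplacian survives for a time of order $1/\nu$. The noise dissipates no $L^p$-norm of $\om$, and its effect on the energy has no evident sign, as was pointed out in \cite{FGL}. We address the following question.

\emph{Does one fixed noise, no matter how weak, force all bounded solutions to relax exponentially fast, at a rate that survives the limit $\nu\to0$?}

We show that it does whenever the noise has finitely many modes and its gradient is statistically isotropic. Eight Brownian motions suffice.

\paragraph{A finite-dimensional example.}
A wave of high frequency $k$ experiences the noise as a random linear strain, so that its frequency performs a diffusion $k_t$ in $\R^2$. If the strain is isotropic, there is $\lambda>0$ such that
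\begin{equation}\label{eq:wave}
\E|k_t|^{-2s}=e^{-\lambda K^2s(1-s)t}|k_0|^{-2s}.
\end{equation}
The noise thus dissipates the $H^{-s}$-norm for $0<s<1$. It is neutral on average for $s=1$, which is exactly the norm conserved by the nonlinearity. The energy $|k_t|^{-2}$ of a single wave nevertheless decays exponentially, because it is a positive martingale with non-degenerate fluctuations.

\paragraph{The nonlinear problem.}
For a superposition of waves with isotropic spectrum these fluctuations cancel. If we use the $H^{-1+\eps}$-norm instead, the noise provides a rate of order $\eps K^2$, while the nonlinear flux of energy to high frequencies may cost a rate of order $\eps\norm\om_\infty$. This settles the question only if the strain of the noise dominates the vorticity. In the opposite regime one has to exclude a sea of small eddies that stays isotropic under straining and keeps returning its energy to small scales.

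We exclude it by a rigidity property of the Euler equations. If the energy does not fluctuate, then certain iterated Lie brackets are small. It turns out that a linear combination of these brackets dominates $\norm{\nabla\pr}_2^2$, where $\pr$ is the pressure. A flow without pressure is a shear flow, and a shear flow carries no flux. The outcome is the following result, stated precisely in Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\begin{theorem}
Let $\xi\ne0$ have finitely many modes and isotropic strain, and let $K>0$ be arbitrary. For every bounded initial vorticity, the velocity decays exponentially at a rate independent of $\nu\in[0,1]$. For non-zero data, the time needed to dissipate half of the enstrophy is of exact order $\log(1/\nu)$.
\end{theorem}

\paragraph{Comments on the literature.}
Stabilisation by skew-symmetric noise goes back to \cite{ACW}. For passive scalars in random flows, exponential mixing and enhanced dissipation are proved in \cite{DKK,BBP,GY,LTZ}. The moment behaviour \eqref{eq:wave} is classical, see \cite{BS}, and the corresponding law for negative Sobolev norms is derived in \cite{CDG}.

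The closest nonlinear result that we know of is due to Luo, Tang and Zhao \cite[Thm.~1.4]{LTZ}. They prove exponential mixing for an Euler equation with regularised Biot--Savart law. Their proof uses a Girsanov transform, a noise with infinitely many modes matched to the regularisation, and an intensity that is large in terms of the datum. For the Euler equations themselves, Flandoli, Galeati and Luo \cite{FGL} obtain energy dissipation on bounded time intervals in a limit where the noise moves to high frequencies. Coghi and Maurelli \cite{CM} use the $H^{-1}$-balance, from which the nonlinearity drops out, to prove well-posedness with rough noise. Without noise, enhanced dissipation is known for small perturbations of special flows, see for instance \cite{BMV}, and generic growth of Sobolev norms for the Euler equations is proved in \cite{AS}.

The combination of local stability with reachability of the uniform state is taken from \cite{GGM}. We also use an argument of Norris type \cite{Nor}, a counting argument modelled on time-frequency analysis \cite{LT,LL}, the flux formula of \cite{CET}, and Pakzad's developability theorem \cite{Pak}.

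\section{Statement of the main result}

Let $\T^2=(\R/2\pi\Z)^2$ and write $\Z^2_0=\Z^2\setminus\{0\}$ as a disjoint union $\Z^2_+\cup(-\Z^2_+)$. Denote by $\vartheta_k$ the polar angle of $k$ and set $k^\perp=(-k_2,k_1)$. Let $\theta\colon\Z^2_0\to\R$ be non-trivial, finitely supported and radially symmetric. For $l\in\Z^2_+$ define
\[
\sigma_l(x)=\theta_l\frac{l^\perp}{|l|}\cos(l\cdot x),\qquad \sigma_{-l}(x)=\theta_l\frac{l^\perp}{|l|}\sin(l\cdot x).
\]
Given independent standard Brownian motions $B^l$, we consider
\begin{equation}\label{eq:SPDE}
\mathrm d\om+u\cdot\nabla\om\dd t+\sqrt2K\sum_{l\in\Z^2_0}\sigma_l\cdot\nabla\om\circ\mathrm dB^l=\nu\Delta\om\dd t,\qquad u=\nabla^\perp\Delta^{-1}\om .
\end{equation}
We say that the noise has \emph{isotropic strain} if
\begin{equation}\label{eq:iso}
\sum_{l\in\Z^2_0}\theta_l^2|l|^2\cos(4\vartheta_l)=0 .
\end{equation}
This single linear condition on $\theta^2$ says that the covariance of $\nabla\xi(x)$ is invariant under rotations. Finally, let $\BM$ be the set of real, mean-free functions with $\norm\om_\infty\le M$.

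\begin{theorem}\label{thm:main}
Assume \eqref{eq:iso} and let $K,M>0$. There exist $\gamma,C>0$, depending only on $\theta$, $K$ and $M$, such that for all $\nu\in[0,1]$ and all $\om_0\in\BM$ the solution of \eqref{eq:SPDE} satisfies
\[
\E\sup_{t\ge0}e^{\gamma t}\bigl(\norm{u_t}_2+\sqrt\nu\,\norm{\om_t}_2\bigr)\le C\norm{\om_0}_2 .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Under the same assumptions, let $\om_0\in\BM\setminus\{0\}$.
\begin{enumerate}
\item[(i)] The dissipation time $T_\nu=\inf\{t:\E\norm{\om_t}_2^2\le\frac12\norm{\om_0}_2^2\}$ satisfies
\[
0<\liminf_{\nu\to0}\frac{T_\nu}{\log(1/\nu)}\le\limsup_{\nu\to0}\frac{T_\nu}{\log(1/\nu)}<\infty .
\]
\item[(ii)] If $\nu=0$, then almost surely $\inf_{t\ge0}e^{-s\gamma t}\norm{\om_t}_{H^s}>0$ for every $s>0$. Moreover, $\delta_0$ is the only invariant probability measure carried by bounded mean-free vorticities.
\end{enumerate}
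\end{corollary}

\paragraph{Technical obstructions.}
In \cite{GGM}, local stability comes from the stable manifold theorem, and parabolic smoothing converts weak closeness to the uniform state into strong closeness. Neither step is uniform in $\nu$. For $\nu=0$ all $L^p$-norms of $\om$ are conserved. Small energy then only means small eddies, whose turnover time remains of order $1/M$. The linearisation at $\om=0$ therefore does not describe solutions of small energy. A Girsanov transform cannot remove the nonlinearity either, since the noise is finite-dimensional.

\paragraph{Strategy of proof.}
We use a quadratic functional $V$ comparable to $\norm\om_{H^{-1+\eps}}^2$. First, every iterated derivative of $V$ along the drift and the noise is bounded by a multiple of $V$, uniformly in small $\eps$. Second, a finite linear combination $\cW V$ of these derivatives dominates the pressure gradient. Third, the pressure gradient dominates the flux. The drift of $V$ is then at most
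\[
-2a\eps V+\eps\,\cW V+CV^{1+\kappa},
\]
where $a>0$ and $\cW$ do not depend on $\eps$. If $V$ is nearly constant on a unit time interval, then $\cW V$ is small and the first term gives a contraction. Otherwise $V^{1/2}$ contracts in expectation by concavity. A control argument brings any solution to the region where $V$ is small.

\begin{remark}
One step of the proof uses compactness, so we obtain no explicit value of $\gamma$. We do not know whether the theorem holds for weak noise without \eqref{eq:iso}, or whether $\gamma$ can be chosen independently of $M$.
\end{remark}

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:quad} constructs $V$ and bounds its derivatives. Section~\ref{sec:pressure} proves the pressure inequality. Section~\ref{sec:decay} treats the flux, local stability and reachability, and proves the main result. Section~\ref{sec:ex} gives examples. The lower bound on $T_\nu$ is proved in Appendix~\ref{app:lower}.

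\section{Preliminaries and notation}\label{sec:prelim}

Integrals over $\T^2$ are taken with respect to normalised Lebesgue measure. We write $p\times q=p_1q_2-p_2q_1$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. The parameters $\theta,K,M$ are fixed. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may depend on them. They never depend on $\nu$, on $\om\in\BM$, on dyadic indices, or on the parameter $\eps$ introduced below.

We use the following standard facts; see \cite{BFM} for $\nu=0$ and \cite{HLN} for $\nu>0$. For $\om_0\in\BM$, equation \eqref{eq:SPDE} has a pathwise unique bounded weak solution, and this solution is a Markov process. By the Lagrangian representation or the maximum principle it stays in $\BM$, and
\[
\norm{\om_t}_2^2+2\nu\int_0^t\norm{\nabla\om_s}_2^2\dd s=\norm{\om_0}_2^2 .
\]
Here and below, terms with a factor $\nu$ are omitted when $\nu=0$.

Fix a smooth radial function $0\le\varphi\le1$ that equals $1$ on $\{|k|\le1\}$ and vanishes on $\{|k|\ge2\}$. Set $P_j=\varphi(2^{-j}D)$ and $\Delta_j=P_j-P_{j-1}$, and let $\varphi_j$ be the symbol of $\Delta_j$. On mean-free functions, $P_{-1}=0$.

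A \emph{symbol of order $m$} is the restriction to $\Z_0^2$ of a smooth, even, complex function $g$ on $\R^2$ with $|\partial^\alpha g|\le C_\alpha(1+|k|)^{m-|\alpha|}$. We define
\[
H_g(\om)=\int\om\,g(D)\om,\qquad e_n(k)=|k|^{-2}e^{2\ii n\vartheta_k}\quad(n\in\Z),\qquad E=H_{e_0}=\norm u_2^2 .
\]
For a symbol $g$ of order $-2$, let $u^g=-\nabla^\perp g(D)\om$. On functionals $F$ of $\om$ we have the derivations
\[
X_gF=-\mathrm DF(\om)[u^g\cdot\nabla\om],\qquad Y_lF=-\mathrm DF(\om)[\sigma_l\cdot\nabla\om].
\]
Thus $X=X_{e_0}$ is the Euler vector field, and the generator of \eqref{eq:SPDE} for $\nu=0$ is
\[
\cA=X+K^2\sum_lY_l^2 .
\]
A \emph{word} is a finite, possibly empty, composition of $X$ and the $Y_l$.

Deterministic identities and inequalities are proved for smooth $\om$. By Lemma~\ref{lem:tree}, the functionals that occur are continuous on some $L^p$ with $p<\infty$. The statements therefore extend to $\BM$ by mollification.

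\section{Quadratic functionals}\label{sec:quad}

\subsection{The action of the noise}

For $l\in\Z^2_+$ define
\[
L_lg(k)=\theta_l^2\frac{(l\times k)^2}{|l|^2}\bigl(g(k+l)+g(k-l)-2g(k)\bigr),\qquad L=\sum_{l\in\Z^2_+}L_l .
\]
The operator $L$ governs the mean spectrum of a passive scalar, see \cite{LTZ}.

\begin{lemma}\label{lem:noise}
For $l\in\Z^2_+$ we have
\[
(Y_l^2+Y_{-l}^2)H_g=H_{L_lg},\qquad [Y_l,[Y_l,X_g]]+[Y_{-l},[Y_{-l},X_g]]=X_{L_lg}.
\]
\end{lemma}

\begin{proof}
The definitions of $H_g$ and $X_g$ make sense with any operator $G$ in place of $g(D)$. In this notation $X_G$ is the derivative in the direction $\{G\om,\om\}$. The operator $T_l=\sigma_l\cdot\nabla$ is skew-symmetric and is a derivation of the Poisson bracket. Hence $Y_lH_G=H_{[T_l,G]}$ and $[Y_l,X_G]=X_{[T_l,G]}$.

Put $a(k)=\theta_l^2(l\times k)^2/|l|^2$. The operators $\sum_\pm T_{\pm l}^2$ and $\sum_\pm T_{\pm l}\,g(D)T_{\pm l}$ are Fourier multipliers with symbols $-a(k)$ and $-\frac12a(k)(g(k+l)+g(k-l))$. Expanding the double commutator gives the claim.
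\end{proof}

Set $N_l=|l|^{-2}(l\times k)\,l\cdot\nabla_k$ and $\mathcal L_l=\theta_l^2|l|^2N_l^2$. These operators preserve homogeneity. If $g$ has order $m$, then by Taylor's formula $L_lg-\mathcal L_lg$ has order $m-2$. Radial symmetry and \eqref{eq:iso} give
\begin{equation}\label{eq:harm}
\sum_l\theta_l^2|l|^2\zeta_l=\sum_l\theta_l^2|l|^2\zeta_l^2=0,\qquad \zeta_l=e^{2\ii\vartheta_l}.
\end{equation}

\begin{lemma}\label{lem:generate}
For each $n\in\Z$ there is a non-commutative complex polynomial $\pi_n$ in the operators $\mathcal L_l$ such that $\pi_n(\mathcal L)e_0=e_n$.
\end{lemma}

\begin{proof}
In polar coordinates, $N_l(|k|^{-2}f(\vartheta))=-|k|^{-2}(\sin^2(\vartheta-\vartheta_l)f)'$. Thus
\[
N_le_n=-\ii n\,e_n+\tfrac\ii2\bigl((n+1)\bar\zeta_le_{n+1}+(n-1)\zeta_le_{n-1}\bigr).
\]
Since $\zeta_{l^\perp}=-\zeta_l$, it follows that
\[
(N_l^2-N_{l^\perp}^2)e_n=(n+1)(2n+1)\bar\zeta_l\,e_{n+1}+(n-1)(2n-1)\zeta_l\,e_{n-1}.
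\]
By \eqref{eq:harm}, $\zeta_l^2$ takes at least two values on the support of $\theta$. We can therefore isolate either term on the right. This produces $e_{n+1}$ from $e_n$ for $n\ge0$, and $e_{n-1}$ from $e_n$ for $n\le0$.
\end{proof}

\subsection{The Lyapunov functional}

\begin{lemma}\label{lem:V}
There are constants $c,C_0>0$ and a real symbol $g_\flat$ of order $-3$ such that, for all $\eps\in(0,\frac12]$, the symbol $g_*=|k|^{2\eps-2}+C_0|k|^{-2}+g_\flat$ satisfies
\[
g_*\asymp|k|^{2\eps-2},\qquad Lg_*\le-c\eps g_*\qquad\text{on }\Z^2_0 .
\]
\end{lemma}

\begin{proof}
With $\alpha=\vartheta_k-\vartheta_l$ we have
\[
N_l^2|k|^{-2s}=|k|^{-2s}\sin^2\alpha\,\bigl(4s(s+1)\cos^2\alpha-2s\bigr).
\]
By \eqref{eq:harm}, only the mean over $\alpha$ survives the summation over $l$. With $\lambda=\frac12\sum_{l\in\Z^2_+}\theta_l^2|l|^2$ we obtain, uniformly in $s\in[\frac12,\frac32]$,
\begin{equation}\label{eq:Lpower}
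L|k|^{-2s}=-\lambda s(1-s)|k|^{-2s}+O(|k|^{-2s-2}).
\end{equation}
Let $f(r)=r^{-2}-r^{-3}$, which is positive and decreasing on $[2,\infty)$, and let $l_*=\max\{|l|:\theta_l\ne0\}$. By \eqref{eq:Lpower} there is $R\ge2+l_*$ such that $L[f(|k|)]\le-\frac\lambda2|k|^{-3}$ for $|k|>R$. The function $g_1(k)=f(\max(|k|,R))$ satisfies the same bound for $|k|>R$. For $|k|\le R$ it is maximal, so $Lg_1\le0$ there.

Let $g_2=|k|^2\mathbf 1_{|k|\le R+l_*}$. Then $Lg_2$ is finitely supported, and it equals $2\sum_{l\in\Z^2_+}\theta_l^2(l\times k)^2>0$ for $|k|\le R$. For small $\delta>0$, the function $g=g_1-\delta g_2$ is therefore positive and satisfies $Lg\le-c|k|^{-3}$ on all of $\Z_0^2$. Moreover, $g-|k|^{-2}$ has order $-3$. By \eqref{eq:Lpower} with $s=1-\eps$, we may take $g_*=|k|^{2\eps-2}+C_0g$ with $C_0$ large.
\end{proof}

From now on we write
\[
V=H_{g_*},\qquad Z=H_{|k|^2g_*},\qquad w_j=4^{\eps j}+C_0 .
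\]
By Plancherel's theorem,
\begin{equation}\label{eq:VZ}
\sum_{j\ge0}w_j4^{-j}\norm{P_j\om}_2^2\lesssim V,\qquad\sum_{j\ge0}w_j4^{-j}\norm{\nabla P_j\om}_2^2\lesssim Z .
\end{equation}
For $j\ge0$ and $n\ge2$ define
\[
[f]_{j,n}=\sup_{h\ge0}2^{-|h-j|/n^2}4^{-h/n}\norm{P_hf}_n .
\]
Since $\norm{P_h\om}_n^n\le\norm{P_h\om}_\infty^{n-2}\norm{P_h\om}_2^2$, the first bound in \eqref{eq:VZ} gives
\begin{equation}\label{eq:sum}
\sum_{j\ge0}w_j[\om]_{j,n}^n\lesssim\norm\om_\infty^{n-2}V\qquad\text{for }\eps\le\frac1{4n}.
\end{equation}
The same bound holds with $1$ and $E$ in place of $w_j$ and $V$. Bernstein's inequality gives $\norm{P_h\om}_\infty\lesssim\min(M,4^hV^{1/2})$. Hence there is an absolute constant $\kappa>0$ such that
\begin{equation}\label{eq:sumlow}
\sum_{j\ge0}2^{-j/16}w_j[\om]_{j,n}^n\lesssim V\sum_{h\ge0}2^{-h/16}\min(M,4^hV^{1/2})\lesssim V^{1+\kappa}
\end{equation}
for $n\in\{3,4\}$ and $\eps\le\frac1{16}$.

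\subsection{Iterated derivatives}

We introduce a class of multilinear forms that is stable under $X_g$ and $Y_l$. A \emph{multiplier at scale $j$} is a multilinear Fourier multiplier with symbol $b(2^{-j}k_1,\dots,2^{-j}k_m)$, where $b\in C_c^\infty(\R^{2m})$. Its kernel is integrable uniformly in $j$, so it obeys all H\"older inequalities. Its output has frequencies $\lesssim2^j$.

\begin{definition}
Consider a finite rooted tree. Each vertex $v$ has a finite list of arguments, consisting of the outputs of its children, of copies of $\om$, and of fixed exponentials $e^{\ii l\cdot x}$. Let $n\ge2$ be the total number of copies of $\om$, and let $d_v$ be their number in the subtree with root $v$. We require $1\le d_v\le n-1$ for every vertex other than the root.

A \emph{labelling} assigns an integer $j_v\ge0$ to each vertex. For each labelling, let $B_v$ be a multiplier at scale $j_v$, and let the output $f_v$ of $v$ be $B_v$ applied to the arguments of $v$. The functions $b$ may depend on the labelling, but range over a bounded subset of $C_c^\infty$. A \emph{tree form of degree $n$ at scale $j$} is a functional
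\[
\Lambda(\om)=4^{-j}\sum_{\text{labellings with }j_{\rm root}=j}\ \prod_{c\text{ child of }v}4^{-(j_c-j_v)_+}\int f_{\rm root},
\]
where the product runs over all edges. We denote by $\Lambda^R$ the part of the sum in which $|j_v-j|\le R$ for all $v$.
\end{definition}

We write $\Lambda(f_1,\dots,f_n)$ for the form obtained by putting different functions in place of the copies of $\om$. In the next lemma, the constants depend only on the tree and on finitely many seminorms of the symbols.

\begin{lemma}\label{lem:tree}
Let $\Lambda$ be a tree form of degree $n$ at scale $j$.
\begin{enumerate}
\item[(i)] We have $|\Lambda(f_1,\dots,f_n)|\lesssim\prod_i[f_i]_{j,n}$. For $\Lambda-\Lambda^R$ the bound holds with an extra factor $2^{-R/(2n)}$.
\item[(ii)] If $g$ has order $-2$, then $X_g\Lambda$ is a finite sum of tree forms of degree $n+1$ at scale $j$. The same holds for $Y_l\Lambda$, with degree $n$. Each new labelling contains the labelling from which it arises.
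\item[(iii)] If a form of degree $m$ results from repeated use of (ii), and one of the symbols $g$ has order $-3$, then its bound in (i) holds with an extra factor $2^{-j/(2m)}$.
\item[(iv)] We have $|\mathrm D\Lambda^R(\om)[\Delta\om]|\le C_R4^{-j}\norm{\nabla P_{j+R+C}\om}_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $f_i$ is an argument of the vertex $v(i)$. It may be replaced by $P_{j_{v(i)}+C}f_i$. Put $\Sigma=\sum_{\rm edges}|j_c-j_v|$, so that $|j_v-j|\le\Sigma$ for all $v$. H\"older's inequality gives
\[
4^{-j}\Bigl|\int f_{\rm root}\Bigr|\lesssim\prod_i4^{(j_{v(i)}-j)/n}\,2^{\Sigma/n^2}[f_i]_{j,n}
=2^{\Sigma/n}\prod_{\rm edges}4^{(j_c-j_v)d_c/n}\prod_i[f_i]_{j,n}.
\]
Since $1\le d_c\le n-1$, each edge contributes at most $4^{-|j_c-j_v|/n}$ once its weight is included. The labelling therefore contributes at most $C2^{-\Sigma/n}\prod_i[f_i]_{j,n}$. Both claims follow by summation.

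(ii) Fix a labelling. Set $U_v=P_{j_v}u^g$ and $D_v=X_g+U_v\cdot\nabla$. Then $X_g\int f_{\rm root}=\int D_{\rm root}f_{\rm root}$. If $v$ has arguments $a_1,\dots,a_m$, then
\[
D_vf_v=\sum_iB_v(\dots,D_va_i,\dots)+\Bigl(U_v\cdot\nabla B_v(a_1,\dots,a_m)-\sum_iB_v(\dots,U_v\cdot\nabla a_i,\dots)\Bigr).
\]
We apply this formula recursively, starting at the root. Four kinds of terms arise, and each adds one vertex with some label $h$. Note that $2^h\Delta_hu^g$ and $\nabla\Delta_hu^g$ are multipliers at scale $h$ applied to $\om$.

\emph{The commutator.} Let $p$ be the frequency of $U_v$ and put $k_i'=2^{-j_v}k_i$. The last bracket has symbol
\[
-\ii\sum_i(\widehat U_v(p)\cdot k_i')\int_0^1p\cdot\nabla_ib(k_1',\dots,k_i'+t2^{-j_v}p,\dots,k_m')\dd t .
\]
It is thus a multiplier at scale $j_v$ with the additional argument $\nabla U_v=\sum_{h\le j_v}\nabla\Delta_hu^g$. This is a new child of $v$ with label $h\le j_v$.

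\emph{An argument $a_i=e^{\ii l\cdot x}$.} Here $D_va_i=\sum_{h\le j_v}\Delta_hu^g\cdot\nabla e^{\ii l\cdot x}$. This is again a new child with label $h\le j_v$.

\emph{An argument $a_i=\om$.} Here $D_v\om=-\sum_{h>j_v}\Delta_hu^g\cdot\nabla\om$. Put $g_h=\varphi_hg$, which is even. After symmetrisation in the two input frequencies $p$ and $k-p$, the term with index $h$ has symbol
\[
-\tfrac12(p\times k)\bigl(g_h(p)-g_h(p-k)\bigr).
\]
Only $|k|\lesssim2^{j_v}$ is relevant. In this range the symbol is a sum of terms $4^{-h}k_\alpha k_\beta$ times symbols of multipliers at scale $h$. We absorb $4^{-j_v}k_\alpha k_\beta$ into $B_v$. What remains is a new child with label $h>j_v$ and with the required weight $4^{-(h-j_v)}$.

\emph{An argument $a_i=f_c$.} Here $D_vf_c=D_cf_c+(U_v-U_c)\cdot\nabla f_c$, and the first term continues the recursion. The second is a sum of terms $\pm\Delta_hu^g\cdot\nabla f_c$ with $h$ between $j_c$ and $j_v$. We insert a vertex with label $h$ and arguments $\om,f_c$ between $v$ and $c$. This leaves the product of the weights unchanged. If $j_c<h\le j_v$, the term is a multiplier at scale $h$, because $f_c$ has frequencies $\lesssim2^h$. If $j_v<h\le j_c$, we write it as $2^{-h}\nabla\cdot(2^h\Delta_hu^g\,f_c)$ and absorb $2^{-h}\nabla$ into $B_v$. Only the frequencies $\lesssim2^h$ of $f_c$ then contribute, and the same conclusion holds.

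The condition on the numbers $d_v$ is preserved in every case. For $Y_l$ we use $D_v=Y_l+\sigma_l\cdot\nabla$ at all vertices. Then $D_v\om=0$, and the other terms only add exponentials to the lists of arguments.

(iii) In the construction above, $g$ enters only through $g_h$, where $h$ is a label. If $g$ has order $-3$, we gain a factor $2^{-h}\le2^{-j/(2m)}2^{\Sigma/(2m)}$. The sum in the proof of (i) still converges.

(iv) The frequencies $k_1,\dots,k_n$ of the copies of $\om$ add up to a fixed vector, determined by the exponentials. We write $\sum_i|k_i|^2=|\sum_ik_i|^2-\sum_{i\ne i'}k_i\cdot k_{i'}$. Each resulting term has at most one derivative on each of two copies of $\om$. We estimate these two copies in $L^2$, using Poincar\'e's inequality where needed, and the others in $L^\infty$.
\end{proof}

We have $V=\sum_jH_{\varphi_jg_*}$, and $w_j^{-1}H_{\varphi_jg_*}$ is a tree form at scale $j$ with a single vertex. Together with \eqref{eq:VZ} and \eqref{eq:sum}, the lemma therefore has the following consequence.

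\begin{corollary}\label{cor:words}
Let $F$ be a word applied to $V$, and let $\eps$ be small in terms of the length of the word. Then $F=\sum_jw_j\Lambda_j$, where each $\Lambda_j$ is a finite sum of tree forms at scale $j$, and $|F|\lesssim V$. The truncation $F^R=\sum_jw_j\Lambda_j^R$ satisfies
\[
|F-F^R|+|\cA(F-F^R)|+\sum_l|Y_l(F-F^R)|\lesssim2^{-cR}V,\qquad|\mathrm DF^R[\Delta\om]|\le C_RZ .
\]
\end{corollary}

\section{The pressure inequality}\label{sec:pressure}

By Lemmas~\ref{lem:noise} and~\ref{lem:generate}, brackets with the noise produce all the vector fields $X_{e_n}$ and all the functionals $H_{e_n}$, up to terms of lower order. In this section we show that the second derivatives $X_{e_\ell}X_{e_m}H_{e_n}$ control the pressure.

\subsection{An identity for double brackets}

Let $\sd=\partial_1+\ii\partial_2$ and $\sdb=\partial_1-\ii\partial_2$. For complex $z$ with $|z|<1$ put
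\[
\sd_z=\frac{\sd-\bar z\sdb}{\sqrt{1-|z|^2}},\qquad\sdb_z=\frac{\sdb-z\sd}{\sqrt{1-|z|^2}} .
\]
These are the operators $\sd$ and $\sdb$ of another system of linear coordinates with unit Jacobian. Define
\[
\psi^z=(\sd_z\sdb_z)^{-1}\om,\qquad\pr^z=2(\sd_z\sdb_z)^{-1}\det\nabla^2\psi^z,\qquad Q(z)=\norm{\sdb_z\pr^z}_2^2 .
\]
Then $\psi=\psi^0$ is the stream function, $\pr=\pr^0$ is the pressure, and $Q(0)=\norm{\nabla\pr}_2^2$. The quantity $Q(z)$ is the value of $\norm{\nabla\pr}_2^2$ after a linear strain of the vorticity.

For $\rho\in(0,1)$, let $\langle\cdot\rangle_\rho$ denote the mean over the circle $|z|^2=\rho$. Set $W(0,0)=0$ and otherwise
\[
W(m,n)=\tfrac12\bigl(1+3\operatorname{sgn}(mn)\bigr)\rho^{\max(|m|,|n|,|m+n|)},
\]
with $\operatorname{sgn}0=0$. Define
\[
\mathcal B_\rho=\frac16\sum_{\ell+m+n=0}\bigl(W(n,\ell)-W(m,\ell)\bigr)X_{e_\ell}X_{e_m}H_{e_n}.
\]

\begin{proposition}\label{prop:identity}
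For every smooth, real, mean-free $\om$,
\begin{equation}\label{eq:identity}
\mathcal B_\rho=Q(0)+2\langle Q\rangle_\rho-3\int\om\nabla\psi\cdot\nabla\langle\pr^z\rangle_\rho .
\end{equation}
Consequently, $Q(0)\le\mathcal B_\rho+3\norm\om_\infty E^{1/2}\langle Q\rangle_\rho^{1/2}$.
\end{proposition}

\begin{proof}
\emph{Step 1 (double brackets).}
Let $S=\sd/\sdb$, which has the even symbol $e^{2\ii\vartheta_k}$. Put $\om_n=S^n\om$ and $\psi_n=S^n\psi$. For half-integers $a$ put $v_a=S^{a-1/2}\sdb^{-1}\om$. Then
\[
\sd\psi_n=v_{n+1/2},\quad\sdb\psi_n=v_{n-1/2},\quad\sd v_a=\om_{a+1/2},\quad\sdb v_a=\om_{a-1/2},\quad\bar v_a=v_{-a}.
\]
The map $\om\mapsto v_a$ has an odd symbol, so $\om v_a$ is mean-free. For half-integers $a,b$ define
\[
C(a,b)=\int\om v_av_b,\qquad J(a,b)=\int\om v_a\bigl(S^{-a-b}(\om v_b)-v_b\,\om_{-a-b}\bigr).
\]
The array $J$ is bounded and symmetric, and it satisfies $J(a,-a)=0$ and $J(-a,-b)=\overline{J(a,b)}$.

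From $\sd f\,\sdb g-\sdb f\,\sd g=-2\ii\{f,g\}$ we get
\begin{align*}
2\ii X_{e_\ell}\om&=\sdb(\om v_{\ell+1/2})-\sd(\om v_{\ell-1/2}),\\
2\ii X_{e_\ell}v_a&=S^{a-1/2}(\om v_{\ell+1/2})-S^{a+1/2}(\om v_{\ell-1/2}).
\end{align*}
Since $H_{e_n}=-\int\om\psi_n$, integration by parts gives
\[
\ii X_{e_m}H_{e_n}=C(m+\hf,n-\hf)-C(m-\hf,n+\hf).
\]
Likewise, if $a+b+\ell=0$, the Leibniz rule and integration by parts give
\[
2\ii X_{e_\ell}C(a,b)=J(a,\ell+\hf)-J(a,\ell-\hf)+J(b,\ell+\hf)-J(b,\ell-\hf).
\]
For a function $f$ of two variables, denote the mixed difference by
\[
f'(x,y)=f(x+\hf,y+\hf)-f(x+\hf,y-\hf)-f(x-\hf,y+\hf)+f(x-\hf,y-\hf).
\]
Combining the last two identities, we find
\begin{equation}\label{eq:double}
2X_{e_\ell}X_{e_m}H_{e_n}=J'(n,\ell)-J'(m,\ell)\qquad\text{for }\ell+m+n=0 .
\end{equation}

\emph{Step 2 (summation by parts).}
Both $W$ and $J'$ are symmetric, and $W(\ell,m)+W(m,n)+W(n,\ell)=0$ whenever $\ell+m+n=0$. Summing over such triples, we obtain $\sum W(m,\ell)J'(n,\ell)=-\frac12\sum WJ'$. Hence \eqref{eq:double} gives
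\[
4\mathcal B_\rho=\sum_{m,n\in\Z}W(m,n)J'(m,n)=\sum_{a,b\in\Z+1/2}W'(a,b)J(a,b).
\]
For integers $i,j\ge0$ put $\beta_{ij}=\frac32(1-\rho)\rho^{i+j}(\mathbf 1_{i=0}+\mathbf 1_{j=0})$. The definition of $W$ yields
\begin{align*}
W'(i+\hf,j+\hf)&=\mathbf 1_{i=j=0}+2(1-\rho)^2\rho^{i+j}-\beta_{ij},\\
W'(i+\hf,-j-\hf)&=-\beta_{ij}\qquad\text{for }i\ne j .
\end{align*}
Since $W'$ is even, the symmetries of $J$ imply
\begin{equation}\label{eq:sbp}
2\mathcal B_\rho=\Re\bigl(J(\hf,\hf)+2I_1-3I_2\bigr),
\end{equation}
where
\begin{align*}
I_1&=(1-\rho)^2\sum_{i,j\ge0}\rho^{i+j}J(i+\hf,j+\hf),\\
I_2&=(1-\rho)\sum_{j\ge0}\rho^j\bigl(J(\hf,j+\hf)+J(-\hf,j+\hf)\bigr).
\end{align*}

\emph{Step 3 (the pressure).}
Write $[T,v]\om=T(v\om)-vT\om$. The function $[S^{-1},\sd\psi]\om$ is mean-free, and applying $\sd$ to it gives $\om^2-|\om_1|^2=4\det\nabla^2\psi$. Therefore
\begin{equation}\label{eq:comm}
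[S^{-1},\sd\psi]\om=2\sdb\pr .
\end{equation}
Next, we have $\nabla\cdot(\om\nabla\psi)=\frac12\Delta|\nabla\psi|^2+2\det\nabla^2\psi$. Also $\int|\nabla\psi|^2\det\nabla^2\psi=0$, because the integrand is the pull-back under $\nabla\psi\colon\T^2\to\R^2$ of an exact two-form. It follows that $\int\om\nabla\psi\cdot\nabla\pr=Q(0)$, and so
\begin{equation}\label{eq:JQ}
\Re J(\hf,\hf)=\Re\int\om\,\sd\psi\,[S^{-1},\sd\psi]\om=2Q(0).
\end{equation}

\emph{Step 4 (the strained pressures).}
The identities \eqref{eq:comm} and \eqref{eq:JQ} also hold in the coordinates associated with $z$. For $|z|^2=\rho$ we have the expansions
\[
\sd_z\psi^z=\sqrt{1-\rho}\sum_{j\ge0}z^jv_{j+1/2},\qquad\sdb_z/\sd_z=-z+(1-\rho)\sum_{m\ge0}\bar z^mS^{-m-1}.
\]
The constant $-z$ drops out of the commutator, so \eqref{eq:comm} becomes
\begin{equation}\label{eq:commz}
2(\sdb-z\sd)\pr^z=(1-\rho)^2\sum_{j,m\ge0}z^j\bar z^m[S^{-m-1},v_{j+1/2}]\om .
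\end{equation}
We first multiply \eqref{eq:commz} by $\om\sum_{i\ge0}z^iv_{i+1/2}$, integrate, and average over $z$. Only the terms with $m=i+j$ remain, and the strained version of \eqref{eq:JQ} gives $\Re I_1=2\langle Q\rangle_\rho$.

We then multiply \eqref{eq:commz} by $\om(v_{1/2}+\bar zv_{-1/2})$ instead. Since $J(-\frac12,\frac12)=0$, this gives
\[
(1-\rho)I_2=2\Bigl\langle\int\om\,(\sd\psi+\bar z\sdb\psi)(\sdb\pr^z-z\sd\pr^z)\Bigr\rangle_\rho .
\]
The term $\bar z\sdb\psi\,\sdb\pr^z-z\sd\psi\,\sd\pr^z$ is purely imaginary. The other two terms have real part $(1-\rho)\nabla\psi\cdot\nabla\pr^z$. Hence $\Re I_2=2\int\om\nabla\psi\cdot\nabla\langle\pr^z\rangle_\rho$. Inserting these values in \eqref{eq:sbp} proves \eqref{eq:identity}.

Finally, let $|k|_z$ be the modulus of the symbol of $\sdb_z$. The ratio $|k|^2/|k|_z^2$ is a Poisson kernel in $z$, so its mean is one. The Cauchy--Schwarz inequality, applied to each Fourier coefficient, gives $\norm{\nabla\langle\pr^z\rangle_\rho}_2^2\le\langle Q\rangle_\rho$. This proves the last assertion.
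\end{proof}

\subsection{Decay of the pressure under strain}

It remains to show that $\langle Q\rangle_\rho$ is small on average as $\rho\to1$, uniformly in $\om$. Let $\mathsf R_\phi$ be the rotation by the angle $\phi$. The next lemma says that only few angular scales can carry two strong waves with nearby directions at the same point.

\begin{lemma}\label{lem:count}
Let $I,I'$ be disjoint compact intervals of positive length. Let $\chi,\chi'\in C_c^\infty(\{k_1\ne0\})$ be even and supported where $k_2/k_1\in I$ and $k_2/k_1\in I'$, respectively. Let $\norm\om_\infty\le1$ and $i\in\Z$, and put
\[
G_{n,\phi}=2^{-i}\operatorname{diag}(1,4^n)\mathsf R_{-\phi},\qquad f_{n,\phi}=\chi(G_{n,\phi}D)\om,\qquad f'_{n,\phi}=\chi'(G_{n,\phi}D)\om .
\]
Then, with constants that depend only on $\chi,\chi',I,I'$,
\[
\sum_{n=1}^N4^n\int_0^\pi\norm{f_{n,\phi}f'_{n,\phi}}_2^2\dd\phi\lesssim N^{1/2}a_i,\qquad a_i=\sum_{C^{-1}\le2^{-i}|k|\le C}|\widehat\om(k)|^2 .
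\]
\end{lemma}

\begin{proof}
The frequencies of $f_{n,\phi}$ and $f'_{n,\phi}$ have modulus $\asymp2^i$. Their directions lie in the arcs $\phi+\arctan(4^{-n}I)$ and $\phi+\arctan(4^{-n}I')$ of $\R/\pi\Z$, which we call arcs of level $n$. These two arcs lie within $C4^{-n}$ of $\phi$. Their lengths and their mutual distance are at least $c4^{-n}$. Both functions are uniformly bounded, and by Plancherel's theorem
\[
4^n\int_0^\pi\bigl(\norm{f_{n,\phi}}_2^2+\norm{f'_{n,\phi}}_2^2\bigr)\dd\phi\lesssim a_i .
\]
Let $\Omega_{n,\phi}$ be the set where both functions have modulus at least $\delta$. The complements of these sets contribute $O(N\delta^2a_i)$ to the sum. We shall prove that
\begin{equation}\label{eq:count}
\sum_{n=1}^N4^n\int_0^\pi|\Omega_{n,\phi}|\dd\phi\lesssim\delta^{-2}a_i .
\end{equation}
The lemma then follows with $\delta=N^{-1/4}$.

Let $n_0$ be a large constant. We may restrict $n$ to one residue class modulo $n_0$. By averaging over translates, we may also replace $4^n\int\mathrm d\phi$ by a sum over an arbitrary grid of $4^{(n-n_0)_+}$ equally spaced angles.

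\emph{Selection of disjoint arcs.} Fix $x$ and go through the pairs $(n,\phi)$ with $x\in\Omega_{n,\phi}$, in order of increasing $n$. We maintain a family of arcs whose mutual distances are at least $c4^{-n'}$, where $n'$ is the larger of the two levels. When we reach $(n,\phi)$, the $2C4^{-n}$-neighbourhood of $\phi$ meets no member of level $n$, by the spacing of the grid. It meets at most one member of lower level, provided $c4^{n_0}>4C$. We discard that member, if there is one, and add both arcs of $(n,\phi)$. Each step increases the size of the family by at least one.

Index all the arcs by $s$. Let $T_s=\chi_s(G_sD)$ be the corresponding operator, and let $F_s$ be the set of $x$ whose final family contains $s$. Then
\[
\sum_{n,\phi}|\Omega_{n,\phi}|\le\sum_s|F_s|,\qquad|T_s\om|\ge\delta\quad\text{on }F_s .
\]

\emph{Almost orthogonality.} Choose $g_s$ with $|g_s|=\mathbf 1_{F_s}$ and with the phase of $T_s\om$. Then
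\begin{equation}\label{eq:dual}
\delta\sum_s|F_s|\le a_i^{1/2}\Bigl\|\sum_sT_s^*g_s\Bigr\|_2 .
\end{equation}
Let $s$ and $s'$ have levels $n\ge n'$. The operator $T_{s'}T_s^*$ vanishes unless the two arcs meet. If they meet, then $|\sin(\phi-\phi')|\lesssim4^{-n'}$, so the matrix
\[
G_{s'}G_s^{-1}=\operatorname{diag}(1,4^{n'})\mathsf R_{\phi-\phi'}\operatorname{diag}(1,4^{-n})
\]
is bounded. The kernel of $T_{s'}T_s^*$ is then bounded by the periodisation $\mathsf k_s$ of
\[
C|\det G_s|^{-1}(1+|G_s^{-\mathsf T}x|)^{-3}.
\]
This function does not depend on $s'$, and $\norm{\mathsf k_s}_1\lesssim1$. Each $x$ lies in $F_{s'}$ for only boundedly many such $s'$, because the arcs selected at $x$ are disjoint and those in question have length at least $c4^{-n}$. Therefore
\[
\Bigl\|\sum_sT_s^*g_s\Bigr\|_2^2\lesssim\sum_s\int\mathsf k_s*\mathbf 1_{F_s}\lesssim\sum_s|F_s| .
\]
Together with \eqref{eq:dual}, this proves \eqref{eq:count}.
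\end{proof}

Let $B$ be the bilinear multiplier with symbol $(p\times q)^2/(|p|^2|q|^2)$, so that $\Delta\pr=2\det\nabla u=B(\om,\om)$. For $h'\le h$ and $1/r+1/r'=1/2$ we have
\begin{equation}\label{eq:B}
\norm{P_iB(\Delta_hf,\Delta_{h'}g)}_2\lesssim\min(1,4^{i-h})\norm{\Delta_hf}_r\norm{\Delta_{h'}g}_{r'} .
\end{equation}
Indeed, $B$ is a sum of products of second-order Riesz transforms, which gives the bound with the factor $1$. If $h>i+4$, the left side vanishes unless $h'\ge h-3$. In that case we use $(p\times q)^2=(p\times k)(k\times q)$, where $k=p+q$.

\begin{proposition}\label{prop:strain}
Let $\rho_n=\bigl(\frac{4^n-1}{4^n+1}\bigr)^2$. For every $\eta>0$ there is $N$ such that, for all bounded mean-free $\om$,
\[
\frac1N\sum_{n=1}^N\langle Q\rangle_{\rho_n}\le\eta\norm\om_\infty^2E .
\]
\end{proposition}

\begin{proof}
We may assume $\norm\om_\infty=1$. For $z=\rho_n^{1/2}e^{-2\ii\phi}$ we have $|k|_z=|Ak|$, where $A=\operatorname{diag}(2^{-n},2^n)\mathsf R_{-\phi}$. In this proof all symbols, including those of $B$ and $\Delta_h$, are composed with $A$, and dyadic indices range over $\Z$. This does not affect the $L^1$-bounds on kernels, so \eqref{eq:B} remains valid.

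Put $E_A=\sum_k|Ak|^{-2}|\widehat\om(k)|^2$. For $\beta\in(0,1)$, let $E_A^\beta$ be the part of this sum in which $Ak$ makes an angle at most $\beta$ with the second axis. Since $|\mathrm d\vartheta_{Ak}/\mathrm d\phi|=|k|^2/|Ak|^2$, we have
\begin{equation}\label{eq:EA}
\langle E_A\rangle_{\rho_n}=E,\qquad\langle E_A^\beta\rangle_{\rho_n}\lesssim\beta E .
\end{equation}

\emph{Radial decomposition.} For $h'\le h$, the function $\Delta_iB(\Delta_h\om,\Delta_{h'}\om)$ vanishes when $i>h+3$. Thus \eqref{eq:B} with $r=\infty$ gives
\[
2^{-i}\norm{\Delta_iB(\Delta_h\om,\Delta_{h'}\om)}_2\lesssim2^{-|i-h|}2^{-(h-h')}\,2^{-h'}\norm{\Delta_{h'}\om}_2 .
\]
By Young's inequality, we may discard the terms with $|i-h|>R$ or $h-h'>R$ at a small cost:
\[
Q(z)\lesssim4^{-R}E_A+C_R\sum_{|h-h'|\le R}4^{-h}\norm{B(\Delta_h\om,\Delta_{h'}\om)}_2^2 .
\]

\emph{Angular decomposition.} We split both arguments with a smooth, equally spaced partition of unity on $\R/\pi\Z$, supported in closed arcs of length at most $\beta$. By anisotropic scaling, the pieces are bounded in $L^\infty$ uniformly in $\beta$. The pieces whose arc contains the direction of the second axis contribute at most $C_RE_A^\beta$.

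Among the other pieces, consider two whose arcs meet. On their supports, the Riesz transform transverse to the first arc has norm $O(\beta)$ on every $L^p$. Hence $B$ has norm $O(\beta^2)$ from $L^2\times L^\infty$ to $L^2$ on this pair. There are $O(1/\beta)$ such pairs, and by the Cauchy--Schwarz inequality they contribute at most $C_R\beta^3E_A$.

For each remaining pair, $B$ is a sum of three products $\chi(2^{-h}AD)\om\cdot\chi'(2^{-h}AD)\om$. Here $\chi,\chi'$ are as in Lemma~\ref{lem:count} and belong to a finite family that depends only on $R$ and $\beta$. With $i=h+n$ we have $2^{-h}A=G_{n,\phi}$ and $4^{-h}=4^{-i}4^n$. Since $\sum_i4^{-i}a_i\lesssim E$, Lemma~\ref{lem:count} and \eqref{eq:EA} give
\[
\frac1N\sum_{n=1}^N\langle Q\rangle_{\rho_n}\le\bigl(C4^{-R}+C_R\beta+C_{R,\beta}N^{-1/2}\bigr)E .
\]
We choose $R$, $\beta$ and $N$ in this order.
\end{proof}

\subsection{The weighted inequality}

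Define
\[
Q_j=4^{-j}\norm{P_j\det\nabla u}_2^2,\qquad\cQ=\sum_{j\ge0}w_jQ_j .
\]

\begin{proposition}\label{prop:pressure}
For every $\eta>0$ there is a finite real linear combination $\cW$ of non-empty words, independent of $\eps$, such that for all sufficiently small $\eps$ and all $\om\in\BM$,
\[
\cQ\le\cW V+\eta V+C_\eta V^{1+\kappa}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1 (a finite combination).}
Let $\delta>0$. By Propositions~\ref{prop:identity} and~\ref{prop:strain}, for large $N$ we have $Q(0)\le N^{-1}\sum_{n\le N}\mathcal B_{\rho_n}+\delta\norm\om_\infty^2E$. The seminorms of $e_n$ grow polynomially in $n$. Lemma~\ref{lem:tree} and \eqref{eq:sum} therefore give
\[
|X_{e_\ell}X_{e_m}H_{e_n}|\lesssim(1+|\ell|+|m|+|n|)^C\norm\om_\infty^2E .
\]
The coefficients of $\mathcal B_\rho$ decay exponentially, so its series can be truncated. Also $\sum_jQ_j\lesssim Q(0)$. We obtain finitely many real coefficients $c_{\ell mn}$, depending only on $\delta$, such that the forms
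\[
\Lambda_j=Q_j-\Re\sum c_{\ell mn}X_{e_\ell}X_{e_m}H_{\varphi_je_n}
\]
satisfy, with an absolute constant $C$,
\begin{equation}\label{eq:unweighted}
\sum_{j\ge0}\Lambda_j(f)\le C\delta\norm f_\infty^2E(f)\qquad\text{for all bounded mean-free }f .
\end{equation}
Summing \eqref{eq:B} with $r=r'=4$ gives $\norm{P_jB(f,g)}_2\lesssim2^j[f]_{j,4}[g]_{j,4}$. Together with Lemma~\ref{lem:tree}, this shows that $|\Lambda_j(f_1,\dots,f_4)|\le C_\delta\prod_i[f_i]_{j,4}$.

\emph{Step 2 (insertion of the weights).}
Put $\om^i=\om-P_{i-1}\om$ for $i\ge0$, so that $\om^0=\om$. The definition of the seminorms gives $[\om^i]_{j,4}\lesssim[\om]_{j,4}$ and
\[
[\om-\om^i]_{j,4}\lesssim2^{-(j-i)/16}[\om]_{i,4}\quad(j\ge i),\qquad[\om^i]_{j,4}\lesssim2^{-(i-j)/16}[\om]_{i,4}\quad(j<i).
\]
Consequently,
\[
\Bigl|\sum_{j\ge i}\Lambda_j(\om)-\sum_{j\ge0}\Lambda_j(\om^i)\Bigr|\le C_\delta\sum_{j\ge0}2^{-|i-j|/16}[\om]_{j,4}^4 ,
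\]
and the left side vanishes for $i=0$. Let $c_0=w_0$, and let $c_i=w_i-w_{i-1}$ for $i\ge1$, so that $0\le c_i\lesssim\eps w_i$ for $i\ge1$. We apply \eqref{eq:unweighted} to $\om^i$, multiply by $c_i$ and sum over $i$. Since $\norm{\om^i}_\infty\lesssim M$ and $\sum_ic_iE(\om^i)\lesssim V$, the bound \eqref{eq:sum} yields, for $\eps\le\frac1{64}$,
\begin{equation}\label{eq:weighted}
\sum_jw_j\Lambda_j(\om)\le(C\delta+C_\delta\eps)V .
\end{equation}

\emph{Step 3 (comparison with words).}
Let $g_n=\pi_n(L)e_0$ and $g_n^*=\pi_n(L)g_*$, where $\pi_n(L)$ is obtained by substituting $L_l$ for $\mathcal L_l$ in the polynomial of Lemma~\ref{lem:generate}. By Lemma~\ref{lem:noise},
\[
\Re\sum c_{\ell mn}X_{g_\ell}X_{g_m}H_{g_n^*}=\cW V
\]
for a real linear combination $\cW$ of non-empty words that does not depend on $\eps$.

The symbol $g_n-e_n$ has order $-3$. Moreover, $\pi_n(\mathcal L)|k|^{2\eps-2}=|k|^{2\eps}(e_n+\eps r_n)$, where $r_n$ is homogeneous of degree $-2$ and smooth uniformly in $\eps$. Hence
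\[
w_j^{-1}\varphi_jg_n^*=\varphi_je_n+(\eps+2^{-j})r_{n,j},
\]
where the $r_{n,j}$ are uniformly bounded symbols of order $-2$ supported in $|k|\asymp2^j$. By Lemma~\ref{lem:tree}(i)--(iii), \eqref{eq:sum} and \eqref{eq:sumlow}, the difference between $\cQ-\cW V$ and $\sum_jw_j\Lambda_j$ is at most $C_\delta(\eps V+V^{1+\kappa})$ in modulus. In view of \eqref{eq:weighted}, it remains to choose first $\delta$ and then $\eps$ small.
\end{proof}

\section{Exponential decay}\label{sec:decay}

\subsection{The energy flux}

For a vector field $u$ on $\R^2$ and $r>0$, put
\[
u_r=\varphi(D/r)u,\qquad\tau_r=\varphi(D/r)(u\otimes u)-u_r\otimes u_r .
\]
We use the following theorem of Pakzad \cite[Prop.~1]{Pak}. \emph{Let $\Omega$ be a disc, and let $f\in H^1(\Omega;\R^2)$ have a gradient that is symmetric and singular almost everywhere. Then $f$ is continuous, and for each $x\in\Omega$ it is constant either near $x$ or on a chord of $\Omega$ through $x$.}

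\begin{lemma}\label{lem:rigid}
For every $\delta>0$ there is $N$ with the following property. Let $u$ be a bounded divergence-free field on $\R^2$ such that
\[
|\operatorname{curl}u|\le M,\qquad|\nabla u_1(0)|\le\delta^{-1},\qquad|\nabla u_1(0):\tau_1(0)|\ge\delta^3 .
\]
Then $\int_{|x|\le N}|\varphi(D/r)\det\nabla u|^2\dd x\ge1/N$ for all $r\ge N$.
\end{lemma}

\begin{proof}
Suppose that for each $N$ there is a counterexample $u^N$ with $r_N\ge N$. Subtracting a constant, we may assume $u_1^N(0)=0$. A dyadic decomposition gives $\norm{u^N-u^N_1}_\infty+\norm{\nabla^2u^N_1}_\infty\lesssim M$, so $|u^N(x)|\le C_\delta(1+|x|^2)$. By interior elliptic estimates the sequence is bounded in $W^{1,4}_{\rm loc}$. A subsequence converges locally uniformly to some $u\in W^{1,4}_{\rm loc}$, and by dominated convergence $|\nabla u_1(0):\tau_1(0)|\ge\delta^3$. For divergence-free fields, $-2\det\nabla u=\nabla\cdot\nabla\cdot(u\otimes u)$. Passing to the limit in this identity shows that $\det\nabla u=0$.

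Apply Pakzad's theorem to $u^\perp$ on larger and larger discs. Every point at which $u$ is not locally constant lies on a full line along which $u$ is constant. The field $u$ is not constant, so each of its level sets has a boundary point and hence contains such a line. Lines that carry different values cannot meet. It follows that all these lines are parallel to a single vector $e$.

Any other line parallel to $e$ consists of points where $u$ is locally constant. Thus $e\cdot\nabla u=0$, and incompressibility gives $u=\text{const}+U(e^\perp\cdot x)e$. Then $\tau_1$ is a multiple of $e\otimes e$, so $\nabla u_1:\tau_1=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:flux}
For every $\eta>0$, all $\eps\le\frac1{16}$ and all $\om\in\BM$,
\[
|XV|\le\eps(\eta V+C_\eta\cQ)+CV^{1+\kappa}.
\]
\end{proposition}

\begin{proof}
We have $XE=0$, and $|XH_{g_\flat}|\lesssim V^{1+\kappa}$ by Lemma~\ref{lem:tree} and \eqref{eq:sumlow}. For the remaining part of $V$ we write
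\[
|k|^{2\eps}=c_\eps\int_0^\infty\bigl(1-\varphi(k/r)^2\bigr)r^{2\eps-1}\dd r,\qquad0<c_\eps\le4\eps .
\]
As in \cite{CET}, $X\norm{u_r}_2^2=2\int\nabla u_r:\tau_r$. On $\T^2\times[\frac12,\infty)$ put
\[
\mathsf s=\nabla u_r,\qquad\mathsf t=r^2\tau_r,\qquad\mathrm d\mu=r^{2\eps-3}\dd x\dd r .
\]
Since $u_r=0$ for $r\le\frac12$, we obtain $|XH_{|k|^{2\eps-2}}|\le8\eps\int|\mathsf s:\mathsf t|\dd\mu$.

Let $r\in[2^{j-1},2^j)$. Then $\norm{\nabla u_r}_p\lesssim\norm{P_{j+1}\om}_p$ for $2\le p\le4$. If $\mathsf k_r$ is the kernel of $\varphi(D/r)$ and $\delta_yu=u(\cdot-y)-u$, then
\begin{equation}\label{eq:CET}
\tau_r=\int\mathsf k_r(y)\,\delta_yu\otimes\delta_yu\dd y-\Bigl(\int\mathsf k_r(y)\,\delta_yu\dd y\Bigr)^{\otimes2}.
\end{equation}
Moreover,
\[
\norm{\delta_yu}_3\lesssim\sum_h\min(|y|,2^{-h})\norm{\Delta_h\om}_3\lesssim(1+2^j|y|)\,2^{-j}4^{j/3}[\om]_{j,3}.
\]
By \eqref{eq:VZ} and \eqref{eq:sum}, it follows that
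\[
\int|\mathsf t|^{3/2}\dd\mu\lesssim V,\qquad\int|\mathsf s|^p\dd\mu\lesssim V\quad(2\le p\le4).
\]

We split the domain into three parts. Where $|\mathsf s|\notin[\delta,\delta^{-1}]$, we have $|\mathsf s|^3\le\delta(|\mathsf s|^2+|\mathsf s|^4)$. By H\"older's inequality, this part contributes $O(\delta^{1/3}V)$ to $\int|\mathsf s:\mathsf t|\dd\mu$. Where $|\mathsf s|\in[\delta,\delta^{-1}]$ and $|\mathsf s:\mathsf t|<\delta^3$, we have $|\mathsf s:\mathsf t|\le\delta|\mathsf s|^2$, which contributes $O(\delta V)$. The remaining set $\Omega$ contributes $O(V^{11/12}\mu(\Omega)^{1/12})$.

Let $N$ be given by Lemma~\ref{lem:rigid} and fix $i$ with $2^i\ge N$. For $(x,r)\in\Omega$ with $r\in[2^{j-1},2^j)$, the lemma applies to the field $y\mapsto ru(x+y/r)$ and gives
\[
1\le N\int_{|y|\le N}|P_{j+i}\det\nabla u|^2(x+y/r)\dd y .
\]
Integration with respect to $\mu$ yields $\mu(\Omega)\le C_\delta\cQ$. We conclude by choosing $\delta$ small and applying Young's inequality.
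\end{proof}

\subsection{Local stability}

Lemmas~\ref{lem:noise} and~\ref{lem:V} give $K^2\sum_lY_l^2V\le-4a\eps V$ for some $a>0$. We apply Proposition~\ref{prop:flux} with $\eta=a$, and then Proposition~\ref{prop:pressure} with $\eta=a/C_a$. After multiplying $\cW$ by $C_a$, we obtain for all small $\eps$
\begin{equation}\label{eq:drift}
\cA V\le-2a\eps V+\eps\,\cW V+CV^{1+\kappa}.
\end{equation}
The combination $\cW$ is now fixed. Only finitely many words occur in the rest of the proof, and we take $\eps$ so small that Corollary~\ref{cor:words} applies to all of them.

Let $\om_0\in\BM\setminus\{0\}$ and write $F_t=F(\om_t)$. Each truncated tree form $\Lambda_j^R$ is a polynomial in finitely many Fourier coefficients, so It\^o's formula applies to it. Summation over $j$ gives It\^o's formula for the functionals $F^R$, and in particular
\begin{equation}\label{eq:ito}
\mathrm dV_t=(\cA V-2\nu Z)_t\dd t+\sqrt2K\sum_l(Y_lV)_t\dd B_t^l .
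\end{equation}
Since $|\cA V|+|Y_lV|\lesssim V$ and $Z\ge0$, the Burkholder--Davis--Gundy and Gronwall inequalities imply
\begin{equation}\label{eq:moments}
\E\sup_{t\le1}V_t^p\le C_pV_0^p\quad(p>0),\qquad\nu\,\E\int_0^1Z_t\dd t\lesssim V_0 .
\end{equation}
We measure the fluctuations and the dissipation by
\[
\norm F_*=\frac1{V_0}\sup_{t\le1}\norm{F_t}_{L^2(\PP)},\qquad\Theta=\norm{V-V_0}_*,\qquad\mathcal D=\frac\nu{V_0}\E\int_0^1Z_t\dd t .
\]

\begin{lemma}\label{lem:norris}
There is $\Theta_0\in(0,\frac14]$, independent of $\eps$, $\nu$ and $\om_0$, such that $\max(\Theta,\mathcal D)\le\Theta_0$ implies $\norm{\cW V}_*\le a/2$.
\end{lemma}

\begin{proof}
Let $F$ be $V-V_0$ or a word applied to $V$. For $0\le s\le t\le1$ define $r_{s,t}$ by
\[
F_t-F_s=\int_s^t(\cA F)_{t'}\dd t'+\sqrt2K\sum_l\int_s^t(Y_lF)_{t'}\dd B^l_{t'}+r_{s,t}.
\]
It\^o's formula for $F^R$, Corollary~\ref{cor:words} and \eqref{eq:moments} give $\E|r_{s,t}|\lesssim(2^{-cR}+C_R\mathcal D)V_0$ for every $R$. The definition of $r_{s,t}$ and \eqref{eq:moments} give $\norm{r_{s,t}}_{L^4(\PP)}\lesssim V_0$. By interpolation, $\norm{r_{s,t}}_{L^2(\PP)}\le o(1)V_0$, where $o(1)$ tends to zero with $\mathcal D$, uniformly in the other parameters. In particular,
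\begin{equation}\label{eq:cont}
\norm{F_t-F_s}_{L^2(\PP)}\lesssim\bigl((t-s)^{1/2}+o(1)\bigr)V_0 .
\end{equation}
We apply \eqref{eq:cont} to $Y_lF$ and to $\cA F$. For $t=s+\tau\le1$ this gives
\begin{align*}
\Bigl\|F_t-F_s-\sqrt2K\sum_l(Y_lF)_s(B^l_t-B^l_s)\Bigr\|_{L^2(\PP)}&\lesssim(\tau+o(1))V_0,\\
\bigl\|\E[F_t-F_s\mid\mathcal F_s]-\tau(\cA F)_s\bigr\|_{L^2(\PP)}&\lesssim(\tau^{3/2}+o(1))V_0 .
\end{align*}
Using \eqref{eq:cont} once more for the times $s>1-\tau$, we arrive at
\[
\norm{\cA F}_*+\sum_l\norm{Y_lF}_*\lesssim\tau^{1/2}+\tau^{-1}\bigl(\norm F_*+o(1)\bigr)\qquad\text{for all }\tau\in(0,1).
\]
Hence, if $\norm F_*$ and $\mathcal D$ tend to zero, so do $\norm{\cA F}_*$ and $\norm{Y_lF}_*$. The same then holds for $\norm{Y_l^2F}_*$, and therefore for $\norm{XF}_*$. Induction on the length of a word, starting from $F=V-V_0$, proves the lemma.
\end{proof}

\begin{proposition}\label{prop:local}
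There are $\eps,\delta,c>0$ such that $\E V_1^{1/2}\le(1-c)V_0^{1/2}$ for all $\nu\in[0,1]$ and all $\om_0\in\BM$ with $V_0\le\delta$.
\end{proposition}

\begin{proof}
By \eqref{eq:drift} and \eqref{eq:moments}, we have $\E\int_0^1(\cA V)_t^+\dd t\le bV_0$ with $b=C(\eps+\delta^\kappa)$. We distinguish three cases.

If $\max(\Theta,\mathcal D)\le\Theta_0$, then $\E V_t\ge\frac34V_0$ for $t\le1$. Lemma~\ref{lem:norris}, \eqref{eq:drift} and \eqref{eq:ito} give
\[
\E V_1\le(1-a\eps+C\delta^\kappa)V_0 .
\]

If $\mathcal D>\Theta_0$, then \eqref{eq:ito} gives $\E V_1\le(1+b-2\Theta_0)V_0$.

If $\Theta>\Theta_0$, choose $t\le1$ such that $y=V_t/V_0$ satisfies $\E(y-1)^2\ge\Theta_0^2$. By the Cauchy--Schwarz inequality and \eqref{eq:moments}, $\E(\sqrt y-1)^2\ge2c'\Theta_0^4$ for some $c'>0$. Since $2\sqrt y=1+y-(\sqrt y-1)^2$ and $\E y\le1+b$, we get $\E\sqrt y\le1+b-c'\Theta_0^4$. The conditional Jensen inequality on $[t,1]$ then gives
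\[
\E V_1^{1/2}\le\E V_t^{1/2}+(bV_0)^{1/2}\le\bigl(1+b+\sqrt b-c'\Theta_0^4\bigr)V_0^{1/2}.
\]

The number $\Theta_0$ does not depend on $\eps$. We may therefore choose first $\eps$ and then $\delta$ so small that all three factors are less than one. In the first two cases we conclude with Jensen's inequality.
\end{proof}

The parameters $\eps$ and $\delta$ are fixed from now on.

\subsection{Reachability}

\begin{lemma}\label{lem:reach}
There is $p>0$ such that $\PP(V_1\le\delta/4)\ge p$ for all $\nu\in[0,1]$ and all $\om_0\in\BM$.
\end{lemma}

\begin{proof}
Since $g_*(k)\to0$ as $|k|\to\infty$, there are a projection $\Pi$ onto finitely many Fourier modes and a number $\delta'>0$ such that $V(f)\le\delta/4$ for all $f\in\BM$ with $\norm{\Pi f}_2\le2\delta'$.

For $l\in\Z^2_+$ with $\theta_l\ne0$, the shear $\sigma_l$ generates the unitary group $U_l^sf(x)=f(x-s\sigma_l(x))$. As $s\to\infty$, $U_l^sf$ converges weakly to the projection of $f$ onto the modes parallel to $l$. It suffices to check this for $f=e^{\ii k\cdot x}$, where it follows from the weak convergence of $e^{\ii s\cos y}$ to zero.

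Take two such modes $l,l'$ that are not parallel, and let $f\in\BM$. Choosing first $s'$ and then $s$ large, we find $U=U_{l'}^{s'}U_l^s$ with $\norm{\Pi Uf}_2<\delta'$. This condition on $f$ is weakly open and $\BM$ is weakly compact. Hence finitely many operators $U$ serve all $f\in\BM$.

Fix $\om_0$, a corresponding $U$, and $\tau\in(0,1)$. Let $v_t=2s\sigma_l/\tau$ on $[0,\tau/2]$ and $v_t=2s'\sigma_{l'}/\tau$ on $(\tau/2,\tau]$. By Girsanov's theorem there is a probability measure $\widetilde\PP$ under which $\om$ solves \eqref{eq:SPDE} with $u+v$ in place of $u$. It satisfies $\E(\mathrm d\widetilde\PP/\mathrm d\PP)^2\le e^{C/\tau}$.

For a mode $k$ in the range of $\Pi$, let $\chi$ solve $\partial_t\chi+v\cdot\nabla\chi=0$ with $\chi_\tau=e^{-\ii k\cdot x}$. Its spatial $C^2$-norm is bounded independently of $\tau$. Testing the equation against $\chi$ and using $\norm{\om_t}_\infty\le M$, we obtain
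\[
\widetilde\E\norm{\Pi\om_\tau-\Pi U\om_0}_2^2\lesssim\tau .
\]
For a small fixed $\tau$, the event $\{V_\tau\le\delta/4\}$ therefore has $\widetilde\PP$-probability at least $\frac12$. By the Cauchy--Schwarz inequality its $\PP$-probability is at least $\frac14e^{-C/\tau}$. This bound is uniform in $\om_0$ and $\nu$, so the claim follows from the Markov property at time $1-\tau$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi=\min(V,\delta)^{1/2}$. If $V_0\le\delta$, then Proposition~\ref{prop:local} gives $\E\Phi_1\le(1-c)\Phi_0$. If $V_0>\delta$, then Lemma~\ref{lem:reach} gives $\E\Phi_1\le(1-p/2)\Phi_0$. On $\BM$ we have $\norm u_2\lesssim V^{1/2}\asymp\Phi\lesssim\norm\om_2$. By the Markov property there is $\gamma>0$ such that
\[
\E V_n^{1/2}\lesssim e^{-2\gamma n}\norm{\om_0}_2\qquad\text{for all integers }n\ge0 .
\]
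The enstrophy is non-increasing and $\norm\om_2^2\lesssim Z$. Applying \eqref{eq:moments} from time $n$, we obtain
\[
\E\sup_{n\le t\le n+1}\norm{u_t}_2+\sqrt\nu\,\E\sup_{t\ge n+1}\norm{\om_t}_2\lesssim\E V_n^{1/2}.
\]
We multiply by $e^{\gamma(n+2)}$ and sum over $n$. On $[0,1]$ we use $\norm{\om_t}_2\le\norm{\om_0}_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The theorem gives $\E\norm{\om_t}_2^2\le C\nu^{-1/2}e^{-\gamma t}\norm{\om_0}_2^2$, which implies the upper bound in (i). The lower bound follows from Lemma~\ref{lem:lower}.

If $\nu=0$, the enstrophy is conserved, and interpolation gives $\norm{\om_0}_2^{1+s}\le\norm{u_t}_2^s\norm{\om_t}_{H^s}$. This proves the growth in (ii). Finally, every bounded solution converges to zero in $H^{-1}$ almost surely. By dominated convergence, an invariant probability measure agrees with $\delta_0$ on bounded $H^{-1}$-continuous functions, and hence equals $\delta_0$.
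\end{proof}

\section{Explicit examples}\label{sec:ex}

\subsection{A noise with eight modes}

Let $\theta_l=1/|l|$ for $|l|\in\{1,\sqrt2\}$ and $\theta_l=0$ otherwise. The two shells contribute $4$ and $-4$ to the sum in \eqref{eq:iso}, so Theorem~\ref{thm:main} applies for every $K>0$. Up to signs, the vector fields are
\[
\binom01\cos x_1,\qquad\binom10\cos x_2,\qquad\frac12\binom1{-1}\cos(x_1+x_2),\qquad\frac12\binom11\cos(x_1-x_2),
\]
together with the same four fields with $\sin$ in place of $\cos$. More generally, any finitely supported, radially symmetric $\theta$ can be made to satisfy \eqref{eq:iso} by increasing $|\theta|$ on one of these two shells.

\subsection{The cellular flow}

Let $\om_0=\cos x_1+\cos x_2$. It maximises the energy among vorticities of the same enstrophy. For $K=0$ the solution is $e^{-\nu t}\om_0$, so $T_\nu=(\log2)/(2\nu)$. With the noise above, $T_\nu$ is of order $\log(1/\nu)$ for every $K>0$.

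This flow also illustrates the algebra of Section~\ref{sec:pressure}. Here $\pr=-\cos x_1\cos x_2$ and $Q(0)=\frac12$. A direct calculation gives $X_{e_1}X_{e_0}H_{e_{-1}}=1$ and
\[
J(\hf,\hf)=1,\qquad J(\hf,\tfrac32)=-1,\qquad J(-\hf,\tfrac32)=0,
\]
in agreement with \eqref{eq:double} and \eqref{eq:JQ}.

\appendix

\section{Lower bound on the dissipation time}\label{app:lower}

The following estimate is the analogue for \eqref{eq:SPDE} of known bounds for passive scalars transported by Sobolev vector fields, see \cite{Seis,HS}.

\begin{lemma}\label{lem:lower}
For every $\om_0\in\BM$ we have, as $\nu\to0$ and uniformly in $t\ge0$,
\[
\E\norm{\om_t}_2^2\ge\norm{\om_0}_2^2-o(1)-\frac{Ct}{\log(1/\nu)} .
\]
\end{lemma}

\begin{proof}
Let $N=\lfloor\frac14\log_2(1/\nu)\rfloor$ and $g(k)=N^{-1}\sum_{j=0}^{N-1}\varphi(2^{-j}k)^2$. Then $H_g(\om)\le\norm\om_2^2$, and $H_g(\om_0)\to\norm{\om_0}_2^2$ as $\nu\to0$. It suffices to show that the drift of $H_g$ is $O(1/N)$ on $\BM$. The viscous term is $O(\nu4^N)$. The noise contributes $K^2H_{Lg}$, and $|Lg|\lesssim1/N$ because $|\nabla^2g|\lesssim N^{-1}(1+|k|)^{-2}$.

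For the nonlinear term, put $\tau^j(v,\om)=P_j(v\om)-P_jv\,P_j\om$ and $f_j=2^{-j}|\nabla P_j\om|$. Then
\[
X\norm{P_j\om}_2^2=2\int\nabla P_j\om\cdot\bigl(\tau^j(u-P_ju,\om)+\tau^j(P_ju,P_{j+2}\om)\bigr).
\]
The sum over $j$ of the first terms is bounded by a multiple of $\sum_j\norm{f_j}_2\,2^j\norm{u-P_ju}_2\lesssim\norm\om_2^2$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator. A function $f$ with frequencies $\lesssim2^j$ satisfies $|\delta_yf|\lesssim|y|(1+2^j|y|)^2\mathcal M(\nabla f)$. The bilinear version of \eqref{eq:CET} therefore bounds the second integrand by $Cf_j\,\mathcal Mf_{j+2}\,\mathcal M^2(\nabla u)$. By the Fefferman--Stein and Littlewood--Paley inequalities, these terms sum to at most $C\norm\om_4^2\norm{\nabla u}_2$. Hence $|XH_g|\lesssim1/N$.
\end{proof}

\end{document}
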